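\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\arcsinh}{arcsinh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{mainagain}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\title[A converse to Sunada's theorem for thin surfaces]
{A converse to Sunada's theorem for thin hyperbolic surfaces and finiteness of length identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

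\begin{document}

\begin{abstract}
We study the identities between lengths of closed geodesics that hold on a pair of isospectral closed hyperbolic surfaces. We prove that, in each genus and up to changes of marking, finitely many systems of such identities account for all isospectral pairs. No lower bound on the systole is assumed.

As an application, we show that two isospectral surfaces with a sufficiently short closed geodesic are commensurable, and in fact come from Sunada's construction. This answers the commensurability question for isospectral surfaces outside a compact subset of each moduli space. For arithmetic surfaces, commensurability was proved by Reid.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two closed orientable hyperbolic surfaces are \emph{isospectral} if their Laplacians have the same eigenvalues with the same multiplicities. By Huber's theorem, this happens exactly when their primitive closed geodesics have the same lengths with the same multiplicities, and the two surfaces then have the same genus (\cite{Huber}, \cite[Chapter 9]{Buser}). McKean \cite{McKean} showed that a surface has only finitely many isospectral partners, and Buser \cite{Buser} and Parlier \cite{Parlier} bounded their number in terms of the genus. Wolpert \cite{Wolpert} showed that a surface outside a proper analytic subset of Teichm\"uller space has no partner but itself. See \cite{BLS} for a recent proof and some variants.

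Non-isometric isospectral surfaces come from two known sources. Vign\'eras \cite{Vigneras} built arithmetic examples from orders in quaternion algebras. Sunada \cite{Sunada} built examples as two quotients of one surface by almost conjugate groups of isometries. In both constructions the surfaces are \emph{commensurable}, meaning that they have a common finite cover. Whether isospectral hyperbolic surfaces must be commensurable is a long-standing question.

Reid \cite{Reid} gave a positive answer for arithmetic surfaces. Prasad and Rapinchuk \cite{PR} treated many other arithmetic locally symmetric spaces, while Lubotzky, Samuels and Vishne \cite{LSV} found counterexamples in higher rank. The positive results recover a field and an algebraic group from the spectrum. These data determine the commensurability class of an arithmetic surface, but not that of a non-arithmetic one, and each genus contains only finitely many arithmetic surfaces. In another direction, Pesce \cite{Pesce} proved a generic converse to Sunada's theorem. There the two manifolds are assumed to have a common finite cover, and the metric ranges over all invariant Riemannian metrics.

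Our starting point is an idea of Baik, Choi and Kim \cite{BCK}, which builds on work of McShane and Parlier \cite{MP}. If an identity between lengths holds throughout a family of surfaces, it can be tested by pinching. The rates at which the lengths grow reveal intersection numbers, and these force the curves in the identity to be twists of one another. The lengths of the twisted curves then determine how the surface is glued from its pieces. In this way they proved that a generic surface is determined by its simple length spectrum.

We apply this idea to the identities $l_X(\gamma)=l_Y(\sigma(\gamma))$, where $\sigma$ is a bijection between the closed geodesics of two isospectral surfaces. In order to pinch, we need one bijection that works along a whole degenerating sequence of pairs. Wolpert's argument supplies such a bijection only when the systole is bounded below. The difficulty is that a geodesic crossing a thin collar is very long, so the number of candidates for its partner is unbounded. Our first result overcomes this.

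\begin{proposition}[Proposition \ref{prop:finite}, informally]
In each genus there are finitely many bijections $\sigma_1,\dots,\sigma_r$ of the set of primitive closed curves such that every isospectral pair $(X,Y)$, suitably marked, satisfies $l_X=l_Y\circ\sigma_j$ for some $j$.
\end{proposition}

The proof combines the Noetherian argument of McKean and Wolpert with the observation that closed curves are well-quasi-ordered by their lengths on a Bers region. It also uses the device, familiar from \cite{Parlier}, of deleting the lengths already accounted for and looking at the shortest one left.

Our main theorem is the following. Sunada pairs are defined in Definition \ref{def:sunada}.

\begin{thm}[Thin isospectral pairs are Sunada pairs]\label{thm:main}
For each $g\ge2$ there exists $\epsilon_g>0$ with the following property. If $X$ and $Y$ are isospectral closed orientable hyperbolic surfaces of genus $g$, and $X$ has a closed geodesic of length less than $\epsilon_g$, then $(X,Y)$ is a Sunada pair. In particular, $X$ and $Y$ are commensurable.
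\end{thm}

We call a surface \emph{thin} if it has a closed geodesic shorter than $\epsilon_g$. By Mumford's compactness theorem, the remaining surfaces form a compact subset of the moduli space. We do not answer the commensurability question on all of that subset, and our proof gives no value for $\epsilon_g$. In the thin part, the theorem describes Wolpert's exceptional set and gives a concrete criterion for a surface to be determined by its spectrum.

\begin{cor}\label{cor:main}
Fix $g\ge 2$.
\begin{enumerate}
\item A thin surface that covers no hyperbolic orbifold with degree $7$ or more is determined up to isometry by its spectrum, among closed orientable hyperbolic surfaces.
\item The thin surfaces with a non-isometric isospectral partner lie in finitely many real-analytic families of dimension at most $(8g+6)/7$, inside the moduli space of dimension $6g-6$.
\item If a connected real-analytic manifold of isospectral pairs contains one thin pair, then it consists of Sunada pairs.
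\end{enumerate}
\end{cor}

\subsection*{Organization of the paper}
Section \ref{sec:back} fixes notation, and records a length formula and the results that we quote. The finiteness statement is proved in Section \ref{sec:finite}. In Section \ref{sec:rigid} we show that length identities which survive pinching come from congruent configurations of geodesics. Theorem \ref{thm:main} and Corollary \ref{cor:main} are deduced in Section \ref{sec:proof}, and Section \ref{sec:questions} lists some questions. Appendix \ref{app} proves a standard lemma on pairs of pants.

\section{Backgrounds}\label{sec:back}

\subsection{Surfaces, curves and matchings}

Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller space $\T$. Isometries are allowed to reverse orientation, and $G=\Isom(\Ha)$ is the full isometry group of the hyperbolic plane. A \emph{line} is a complete geodesic in $\Ha$.

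A \emph{curve} is a nontrivial free homotopy class of unoriented loops on $S$, not necessarily simple. We write $l_X(\gamma)$ for the length of its geodesic representative on $X$, and $i(\cdot,\cdot)$ for the geometric intersection number. Let $\CC$ be the set of primitive curves. Every curve is $\gamma^e$ for a unique $\gamma\in\CC$ and a unique $e\geq1$, called its \emph{exponent}. A \emph{multicurve} is a nonempty set of disjoint simple curves.

A \emph{matching} is a bijection $\sigma:\CC\to\CC$, extended to all curves by $\sigma(\gamma^e)=\sigma(\gamma)^e$. We put
\[
Z_\sigma=\{(X,Y)\in\T\times\T:\ l_X(\gamma)=l_Y(\sigma(\gamma))\text{ for all }\gamma\in\CC\}.
\]
Thus $X$ and $Y$ are isospectral if and only if $(X,Y)$ lies in some $Z_\sigma$.

\begin{lem}\label{lem:noether}
Any system of equations $l_X(\gamma)=l_Y(\delta)$ on $\T\times\T$, indexed by a set of pairs of curves $(\gamma,\delta)$, is equivalent to a finite subsystem.
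\end{lem}

\begin{proof}
Each equation says that two squared traces agree. It is therefore polynomial in the entries of the matrices representing a finite generating set of $\pi_1(S)$ on $X$ and on $Y$. Now apply Hilbert's basis theorem.
\end{proof}

\begin{definition}\label{def:sunada}
We call $(X,Y)$ a \emph{Sunada pair} if there are a closed hyperbolic surface $W$, a finite group $F$ of isometries of $W$, and subgroups $H_1,H_2\le F$ acting freely, such that $X$ is isometric to $W/H_1$, $Y$ is isometric to $W/H_2$, and the permutation characters of $F$ on $H_1\backslash F$ and on $H_2\backslash F$ are equal.
\end{definition}

\subsection{Chains and twists}\label{sub:chains}

A \emph{chain} is a sequence $(L_i)_{i\in\Z}$ of pairwise ultraparallel lines in which each $L_i$ separates $L_{i-1}$ from $L_{i+1}$. Orient $L_i$ so that $L_{i+1}$ lies on its right. The \emph{distances} of the chain are $d_i=d(L_{i-1},L_i)$. Its \emph{offset} $x_i$ is the signed distance along $L_i$ from the foot of the common perpendicular with $L_{i-1}$ to the foot of the common perpendicular with $L_{i+1}$.

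Distances and offsets determine a chain up to an orientation-preserving isometry. A reflection changes the sign of every offset. Listing the lines in the opposite order does not change the offset along any line.

Suppose that an orientation-preserving isometry $\gamma$ satisfies $\gamma L_i=L_{i+q}$ for all $i$, where $q\ge1$. Following the perpendiculars and the lines for one period, we see that $\gamma$ is conjugate to $A(d_1)E(x_1)\cdots A(d_q)E(x_q)$, where
\[
A(d)=\begin{pmatrix}\cosh\frac d2&\sinh\frac d2\\[2pt] \sinh\frac d2&\cosh\frac d2\end{pmatrix},
\qquad
E(x)=\begin{pmatrix}e^{x/2}&0\\0&e^{-x/2}\end{pmatrix}.
\]
Index rows and columns by $+1$ and $-1$. Taking the trace, we find that the translation length $l(\gamma)$ is given by
\begin{equation}\label{eq:trace}
2\cosh\frac{l(\gamma)}2=\sum_{\eps\in\{\pm1\}^{q}}\ \prod_{i=1}^q A(d_i)_{\eps_{i-1},\eps_i}\,e^{\eps_ix_i/2},
\qquad \eps_0:=\eps_q .
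\end{equation}
All the terms of this sum are positive. We also note that
\begin{equation}\label{eq:J}
\log A(d)_{\eps,\eps'}=\tfrac12\log\bigl(\cosh\tfrac d2\,\sinh\tfrac d2\bigr)+J(d)\,\eps\eps',
\qquad J(d)=\tfrac12\log\coth\tfrac d2 .
\end{equation}
The function $J$ is positive and injective on $(0,\infty)$.

Now let $X=\Gamma\backslash\Ha$, let $m$ be a multicurve, and let $\LL$ be the set of lines covering the geodesics of $m$. Let $\gamma\in\Gamma$ satisfy $q=i(\gamma,m)>0$. The lines of $\LL$ that cross the axis of $\gamma$ form a chain with $\gamma L_i=L_{i+q}$, which we call the chain of $\gamma$. Let $t_i$ be the generator of the stabilizer of $L_i$ in $\Gamma$ that translates in the positive direction, and let $\ell_i$ be its translation length. For $k\in\Z^q$ put
\begin{equation}\label{eq:twist}
\gamma_k=t_1^{k_1}\cdots t_q^{k_q}\,\gamma .
\end{equation}
The chain of $\gamma_k$ runs through $L_0,\ L_1,\ t_1^{k_1}L_2,\ t_1^{k_1}t_2^{k_2}L_3$, and so on. It has the same distances $d_i$, and its offsets are $x_i+k_i\ell_i$.

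We call the set of curves $\{\gamma_k:k\in\Z^q\}$ an \emph{$m$-family}. Its members are obtained from $\gamma$ by twisting independently at each crossing with $m$, so the family does not depend on $X$. Two curves lie in one $m$-family exactly when $m$ cuts them into the same cyclic sequence of arcs, up to homotopies in which the endpoints slide along $m$.

\subsection{Bers regions and pinching}

Fix a pants decomposition $P$ of $S$, with Fenchel--Nielsen coordinates $(\ell_a,\tau_a)_{a\in P}$, the twists being measured in length. The \emph{Bers region} of $P$ is
\[
\B=\{X\in\T:\ 0<\ell_a\le 26(g-1)\text{ and }0\le\tau_a\le\ell_a\text{ for all }a\in P\}.
\]

\begin{fact}[Bers; see {\cite[Chapter 5]{Buser}}]\label{fact:bers}
There are finitely many Bers regions such that every closed orientable hyperbolic surface of genus $g$ is isometric to a point of one of them.
\end{fact}

For $X\in\B$ and $a\in P$ put
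\[
w_a=w_a(X)=\arcsinh\frac1{2\sinh(\ell_a/2)} .
\]
By the collar lemma \cite[Theorem 4.1.1]{Buser}, the closed $w_a$-neighborhoods of the geodesics $a\in P$ are disjoint annuli. There are constants $c,C>0$ such that $w_a\ge c$ and $e^{-w_a}\le C\ell_a$ on $\B$.

Let $b$ be an essential homotopy class of arcs in one of the pairs of pants, with endpoints sliding on $a$ and $a'$. The arcs need not be simple. Let $d_b$ be the length of the geodesic in this class that is perpendicular to the boundary, and put $r_b=d_b-w_a-w_{a'}$. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lem:pants}
Let $\B$ be the Bers region of $P$.
\begin{enumerate}
\item Each $r_b$ is nonnegative and bounded on $\B$. For each $R$, only finitely many $b$ satisfy $r_b(X)\le R$ for some $X\in\B$.
\item Consider the non-peripheral curves contained in the pairs of pants. Each has bounded length on $\B$, and these lengths have a common positive lower bound. For each $R$, only finitely many of these curves have length at most $R$ at some $X\in\B$.
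\item If $i(\gamma,P)>0$, then the offsets of the chain of $\gamma$ satisfy $|x_i|\le C_\gamma\ell_i$ on $\B$, for a constant $C_\gamma$.
\end{enumerate}
\end{lem}

Suppose that $P$ cuts $\gamma$ into arcs $b_1,\dots,b_q$, and put $W_X(\gamma)=2\sum_{a\in P}i(\gamma,a)w_a$. The distances of the chain of $\gamma$ add up to $W_X(\gamma)+\sum r_{b_i}$. Since $\sum d_i\le l_X(\gamma)\le\sum d_i+\sum|x_i|$, there is a constant $C'_\gamma$ such that
\begin{equation}\label{eq:pinch}
W_X(\gamma)+\sum_{i=1}^q r_{b_i}\ \le\ l_X(\gamma)\ \le\ W_X(\gamma)+C'_\gamma\qquad(X\in\B).
\end{equation}
This is a uniform form of the pinching estimate used in \cite{BCK}. Keeping only one term of \eqref{eq:trace} and using $d_i\ge c$, we also get
\begin{equation}\label{eq:lower}
l_X(\gamma)\ \ge\ W_X(\gamma)+\sum_{i=1}^q|x_i|-Cq\qquad(X\in\B),
\end{equation}
with $C$ depending only on $g$.

\subsection{Results from algebra and arithmetic}

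\begin{fact}[Laurent \cite{Laurent}]\label{fact:laurent}
Let $A$ be a finitely generated subgroup of $(\mathbb C^*)^n$ and let $V\subseteq(\mathbb C^*)^n$ be an algebraic subset. Then $V\cap A$ is a finite union of cosets of subgroups of $A$.
\end{fact}

\begin{fact}[Neumann \cite{Neumann}]\label{fact:neumann}
If a group is the union of finitely many cosets of subgroups, then one of these subgroups has finite index.
\end{fact}

\begin{fact}\label{fact:comm}
Let $g\geq 2$.
\begin{enumerate}
\item \textup{(Borel \cite{Borel})} There are only finitely many arithmetic closed hyperbolic surfaces of genus $g$.
\item \textup{(Margulis \cite[Chapter IX]{Margulis})} If the closed surface $\Gamma\backslash\Ha$ of genus $g$ is not arithmetic, then the commensurator $\Lambda$ of $\Gamma$ in $G$ is discrete.
\end{enumerate}
\end{fact}

In (2) we have $[\Lambda:\Gamma]\le168(g-1)$, since a hyperbolic $2$-orbifold has area at least $\pi/42$.

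\section{Finiteness of length identities}\label{sec:finite}

\subsection{Comparing curves on a Bers region}

Fix a Bers region $\B$, with pants decomposition $P$. Write $\gamma\prec\gamma'$ if $l_X(\gamma)<l_X(\gamma')$ for \emph{every} $X\in\B$. Twisting around a short curve changes lengths very little, so the next lemma needs some care.

\begin{lem}\label{lem:twistorder}
Let $q=i(\gamma,P)>0$ and let $I\subseteq\{1,\dots,q\}$ be nonempty. There exists $K$ such that $\gamma\prec\gamma_k$ whenever $|k_i|\ge K$ for all $i\in I$ and $k_i=0$ for all $i\notin I$.
\end{lem}

\begin{proof}
The constants $c,C>0$ below depend on $\gamma$, but not on $X\in\B$ or on $k$. Put a probability measure on $\{\pm1\}^q$ by giving $\eps$ a mass proportional to
\[
\prod_{i=1}^qA(d_i)_{\eps_{i-1},\eps_i}\ \prod_{i\notin I}e^{\eps_ix_i/2},
\]
and let $\mathbb E$ denote the expectation. For $y\in\R^I$ put
\[
\Phi(y)=\mathbb E\exp\Bigl(\tfrac12\sum_{i\in I}\eps_iy_i\Bigr),\qquad |y|=\sum_{i\in I}|y_i| .
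\]
Let $y=(x_i)_{i\in I}$ and $y'=(x_i+k_i\ell_i)_{i\in I}$. By \eqref{eq:trace}, we have to show that $\Phi(y)<\Phi(y')$.

The $d_i$ are bounded below and the $x_i$ are bounded, so every $\eps$ has mass at least $c$. For $i\in I$, changing the sign of $\eps_i$ multiplies the mass by $\tanh(d_i/2)^{\pm1}\tanh(d_{i+1}/2)^{\pm1}$, or leaves it unchanged if $q=1$. Both $d_i$ and $d_{i+1}$ are at least $w_a$, where $a$ is the curve covered by $L_i$. This factor is therefore $1+O(\ell_i)$, and
\[
|\mathbb E\,\eps_i|\le C\lambda\quad(i\in I),\qquad\text{where }\lambda=\max_{i\in I}\ell_i .
\]

By Lemma \ref{lem:pants}(3) we have $|y|\le C\lambda$. As $\lambda$ is bounded, Taylor's formula gives
\[
\Phi(y)\le1+C\lambda^2 .
\]
For $y'$ we use the inequality $e^s\ge1+s+\frac12\max(s,0)^2$. Since $\sum_{i\in I}\eps_iy_i'=|y'|$ for some $\eps$, we get
\[
\Phi(y')\ge1-C\lambda|y'|+c|y'|^2 .
\]
Finally, $|y'|\ge(K-C)\lambda$. Hence $\Phi(y')>\Phi(y)$ once $K$ is large enough.
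\end{proof}

\begin{proposition}\label{prop:wqo}
For every infinite sequence $\gamma^{(1)},\gamma^{(2)},\dots$ of distinct primitive curves, there exist $i<j$ with $\gamma^{(i)}\prec\gamma^{(j)}$.
\end{proposition}

\begin{proof}
We pass to subsequences freely. We may assume that no term belongs to $P$, and that $i(\gamma^{(j)},a)$ is nondecreasing in $j$ for each $a\in P$. If all terms are disjoint from $P$, then Lemma \ref{lem:pants}(2) gives $\gamma^{(1)}\prec\gamma^{(j)}$ for large $j$. So assume that $q_j=i(\gamma^{(j)},P)>0$ for all $j$. By \eqref{eq:pinch},
\[
l_X(\gamma^{(j)})-l_X(\gamma^{(1)})\ \ge\ c\,(q_j-q_1)+\sum_b r_b(X)-C'_{\gamma^{(1)}}\qquad(X\in\B),
\]
where $b$ runs over the arcs of $\gamma^{(j)}$. By Lemma \ref{lem:pants}(1), we are done if $q_j$ is unbounded, or if infinitely many classes of arcs occur.

Otherwise we may assume that all terms lie in one $P$-family, and that each coordinate of their parameters $k$ is constant or tends to $\pm\infty$. The terms are distinct, so some coordinate is not constant. Reparametrize the family so that the first term has $k=0$, and apply Lemma \ref{lem:twistorder}.
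\end{proof}

\subsection{Finitely many matchings}

\begin{proposition}\label{prop:finite}
Let $\B$ and $\B'$ be Bers regions. There are finitely many matchings $\sigma_1,\dots,\sigma_r$ such that every isospectral pair in $\B\times\B'$ lies in some $Z_{\sigma_j}$.
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the set of isospectral pairs in $\B\times\B'$, and suppose that no finite collection of sets $Z_\sigma$ covers it. Then some ultrafilter on $\mathcal I$ contains all the sets $\mathcal I\setminus Z_\sigma$. We say that a statement holds for \emph{most} pairs if it holds on a member of this ultrafilter.

Let $\mathcal D$ be the disjoint union of a left copy and a right copy of $\CC$. Each $\gamma\in\mathcal D$ gives a function $l(\gamma)$ of $(X,Y)\in\mathcal I$, equal to $l_X(\gamma)$ for the left copy and to $l_Y(\gamma)$ for the right copy. Proposition \ref{prop:wqo} gives the following.
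\begin{itemize}
\item[$(*)$] In every infinite sequence of distinct elements of $\mathcal D$, some term is strictly shorter than a later term at every point of $\mathcal I$.
\end{itemize}

Declare $\gamma\le\gamma'$ if $l(\gamma)\le l(\gamma')$ for most pairs. This is a total preorder, and we call its equivalence classes \emph{levels}. By $(*)$, there is no infinite nonincreasing sequence of distinct elements. Hence each level is finite and the levels are well-ordered. Call a level \emph{balanced} if it has equally many left and right elements.

If all levels were balanced, pairing off the elements of each level would give a matching $\sigma$. Each equation defining $Z_\sigma$ would hold for most pairs. By Lemma \ref{lem:noether}, most pairs would then lie in $Z_\sigma$, contrary to the choice of the ultrafilter.

So let $\mathcal D_0$ be the lowest unbalanced level. Let $\mathcal D_-$ and $\mathcal D_+$ be the unions of the lower and of the higher levels. Pair off the left and right elements of $\mathcal D_-$, level by level. We claim that most pairs satisfy all of the following:
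\begin{enumerate}
\item any two paired elements of $\mathcal D_-$ have the same length;
\item all elements of $\mathcal D_0$ have the same length $L$;
\item all elements of $\mathcal D_+$ have length greater than $L$.
\end{enumerate}
The first follows from Lemma \ref{lem:noether}, and the second from the finiteness of $\mathcal D_0$. For the third, note that there is a finite set $\mathcal D_1\subseteq\mathcal D_+$ such that each element of $\mathcal D_+\setminus\mathcal D_1$ is everywhere longer than some element of $\mathcal D_1$. Otherwise we could choose, term by term, a sequence in $\mathcal D_+$ violating $(*)$. So (3) reduces to finitely many inequalities, each of which holds for most pairs.

Take a pair $(X,Y)$ satisfying (1)--(3), and compare the multiplicities of $L$ in the two length spectra. The set $\mathcal D_-$ contributes equally to them, $\mathcal D_+$ contributes nothing, and $\mathcal D_0$ contributes unequally. Multiplicities are finite, so $X$ and $Y$ are not isospectral. This is a contradiction.
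\end{proof}

\section{Rigidity of length identities}\label{sec:rigid}

\subsection{From length identities to twists}

We first carry out the pinching step, following the idea of \cite[Section 3]{BCK}.

\begin{lem}\label{lem:families}
Let $\B,\B'$ be the Bers regions of $P,P'$, let $\sigma$ be a matching, and let $(X_n,Y_n)$ be a sequence in $Z_\sigma\cap(\B\times\B')$ along which the lengths of all pants curves converge. Let $m\subseteq P$ and $m'\subseteq P'$ consist of the curves whose lengths tend to $0$, and assume that both are nonempty. Then $\sigma$ maps each $m$-family into a finite union of $m'$-families.
\end{lem}

\begin{proof}
Let $\{\gamma_k\}$ be an $m$-family and let $\mathcal E$ be its image under $\sigma$. By \eqref{eq:pinch}, we have $l_{X_n}(\gamma_k)\to\infty$ for each $k$. By \eqref{eq:trace}, the ratio of $\cosh(l_{X_n}(\gamma_k)/2)$ to $\cosh(l_{X_n}(\gamma)/2)$ lies between the two numbers $\exp(\pm\frac12\sum|k_i|\ell_i)$, and these tend to $1$. Therefore
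\begin{equation}\label{eq:same}
l_{Y_n}(\delta)\to\infty\quad\text{and}\quad l_{Y_n}(\delta)-l_{Y_n}(\delta')\to0\qquad\text{for all }\delta,\delta'\in\mathcal E .
\end{equation}

Put $v(\delta)=(i(\delta,a))_{a\in m'}$ and $V_n(\delta)=2\sum_{a\in m'}i(\delta,a)\,w_a(Y_n)$. By \eqref{eq:pinch} and Lemma \ref{lem:pants}(2), the difference $l_{Y_n}(\delta)-V_n(\delta)$ is bounded in $n$ for each curve $\delta$. Since $w_a(Y_n)\to\infty$ for $a\in m'$, it follows from \eqref{eq:same} that the vectors in $v(\mathcal E)$ are nonzero, and that no two distinct ones are comparable coordinatewise. By Dickson's lemma, $v(\mathcal E)$ is finite.

Fix one of these vectors, and consider the curves $\delta\in\mathcal E$ that give it. By \eqref{eq:same}, the number
\[
R=\limsup_{n\to\infty}\bigl(l_{Y_n}(\delta)-V_n(\delta)\bigr)
\]
is the same for all of them. By \eqref{eq:pinch}, the number of crossings of $\delta$ with $P'\setminus m'$ is bounded in terms of $R$, and each arc $b$ of $\delta$ satisfies $r_b(Y_n)\le R+1$ for some $n$. By Lemma \ref{lem:pants}(1), these curves lie in finitely many $P'$-families.

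Inside one $P'$-family, \eqref{eq:lower} bounds the twist parameters at the crossings with $P'\setminus m'$, because the lengths of those pants curves stay away from $0$. Members that differ only by twists at crossings with $m'$ lie in one $m'$-family.
\end{proof}

\subsection{From twists to configurations of lines}

In the rest of this section, $X=\Gamma\backslash\Ha$ and $Y=\Gamma'\backslash\Ha$ are fixed closed surfaces, with multicurves $m$ and $m'$ covered by the sets of lines $\LL$ and $\LL'$. Fix an integer $M\ge1$ such that
\begin{equation}\label{eq:M}
M\,l_X(a)\in\Z\,l_Y(a')\quad\text{whenever }a\in m,\ a'\in m'\text{ and }l_X(a)/l_Y(a')\in\mathbb Q .
\end{equation}

The next proposition says that two sufficiently general twisted curves can have the same length only if their chains fit together.

\begin{proposition}\label{prop:rigid}
Let $\gamma\in\Gamma$ have chain $(L_i)$, with $q=i(\gamma,m)\ge3$, and let $\delta\in\Gamma'$ satisfy $p=i(\delta,m')>0$. There is a finite union $\mathcal H$ of affine hyperplanes of $\R^q$ with the following property. If $k\in M\Z^q\setminus\mathcal H$, $j\in\Z^p$ and $l_X(\gamma_k)=l_Y(\delta_j)$, then some $h\in G$ satisfies
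\[
h\gamma_kh^{-1}=\delta_j^{\pm1}\qquad\text{and}\qquad hL_i\in\LL'\ \text{ for all }i\in\Z .
\]
\end{proposition}

\begin{proof}
Let $\ell_1,\dots,\ell_q$ and $\ell'_1,\dots,\ell'_p$ be the translation lengths attached to the two chains in Section \ref{sub:chains}.

\emph{Step 1. One equality gives an identity.} By \eqref{eq:trace}, the equation $l_X(\gamma_k)=l_Y(\delta_j)$ is a Laurent polynomial equation in the numbers $e^{k_i\ell_i/2}$ and $e^{j_r\ell_r'/2}$. These numbers embed $\Z^q\times\Z^p$ as a subgroup of $(\mathbb C^*)^{q+p}$. By Fact \ref{fact:laurent}, the solutions $(k,j)$ form a finite union of cosets of subgroups of $\Z^q\times\Z^p$. Choose $\mathcal H$ to contain the projections to $\Z^q$ of those cosets whose projections have rank less than $q$.

Let $(k,j)$ be as in the statement. It lies in a coset whose projection has rank $q$. Hence there are a finite-index subgroup $U\le\Z^q$ and a homomorphism $B:U\to\Z^p$, given by a rational matrix, such that
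\begin{equation}\label{eq:identity}
l_X(\gamma_{k+u})=l_Y(\delta_{j+Bu})\qquad\text{for all }u\in U .
\end{equation}

\emph{Step 2. The crossings correspond.} Put $y_i=u_i\ell_i$, and write $(Bu)_r\,\ell'_r=\sum_ic_{ri}y_i$. By \eqref{eq:trace}, the identity \eqref{eq:identity} is an equality between two sums of exponentials of real linear forms in $y$, valid on a lattice in $\R^q$. Distinct forms give distinct characters of the lattice, and these are linearly independent. All the coefficients are positive, so no terms cancel. The same forms therefore occur on both sides:
\[
\Bigl\{\Bigl(\sum_r\eta_rc_{ri}\Bigr)_{i=1}^q:\ \eta\in\{\pm1\}^p\Bigr\}=\{\pm1\}^q .
\]
If two of the numbers $c_{1i},\dots,c_{pi}$ were nonzero, the $i$-th coordinate would take at least three values. So for each $i$ exactly one of them is nonzero, say $c_{r(i),i}$, and it equals a sign $s_i$. The map $i\mapsto r(i)$ is injective, since the product of two different coordinates is not constant on $\{\pm1\}^q$. As $B$ is rational, we also have
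\begin{equation}\label{eq:rational}
\ell_i/\ell'_{r(i)}\in\mathbb Q .
\end{equation}

\emph{Step 3. The chains are congruent.} Delete from the chain of $\delta_j$ every line whose index modulo $p$ is not of the form $r(i)$. What remains is a chain that $\delta_j$ shifts by $q$ places. Renumber it, and let $\rho(i)\in\Z/q$ be the new index of $r(i)$. Let $d'_\rho$ and $x'_\rho$ be its distances and offsets, and let $d_i$ and $x_i$ now denote those of the chain of $\gamma_k$.

Passing from $\delta_j$ to $\delta_{j+Bu}$ involves no twisting along the deleted lines. It keeps the distances $d'_\rho$ and adds $s_iy_i$ to $x'_{\rho(i)}$. So we may compute the right side of \eqref{eq:identity} by applying \eqref{eq:trace} to the smaller chain. Compare the coefficients of $\exp(\frac12\sum\eps_iy_i)$ on the two sides and take logarithms. With $\eta_{\rho(i)}=s_i\eps_i$, formula \eqref{eq:J} gives
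\[
\sum_iJ(d_i)\,\eps_{i-1}\eps_i+\tfrac12\sum_ix_i\eps_i
=\text{const}+\sum_\rho J(d'_\rho)\,\eta_{\rho-1}\eta_\rho+\tfrac12\sum_\rho x'_\rho\eta_\rho
\]
for all $\eps\in\{\pm1\}^q$.

Squarefree monomials are linearly independent functions on $\{\pm1\}^q$, and the $q$ monomials $\eps_{i-1}\eps_i$ are distinct because $q\ge3$. As $J>0$, the quadratic terms show that $\rho$ preserves adjacency in $\Z/q$, so that $\rho(i)=\rho(0)\pm i$. They also show that all the $s_i$ equal a single sign $s$. As $J$ is injective, corresponding distances are equal. The linear terms give $x'_{\rho(i)}=sx_i$.

Hence some $h\in G$ carries the chain of $\gamma_k$ onto the smaller chain, possibly in reverse order. The isometry $h\gamma_kh^{-1}$ then shifts the smaller chain by $\pm q$. An orientation-preserving isometry that preserves each of two ultraparallel lines is trivial, so $h\gamma_kh^{-1}=\delta_j^{\pm1}$.

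\emph{Step 4. Untwisting.} Put $g_0=1$ and $g_i=t_1^{k_1}\cdots t_i^{k_i}$. For $1\le i\le q$, the $i$-th line in the chain of $\gamma_k$ is $g_{i-1}L_i$, and $g_ig_{i-1}^{-1}$ translates along it by $k_i\ell_i$. The image of this line under $h$ lies in $\LL'$, and the stabilizer of the image in $\Gamma'$ is generated by a translation of length $\ell'_{r(i)}$. Since $M$ divides $k_i$, it follows from \eqref{eq:M} and \eqref{eq:rational} that $hg_ig_{i-1}^{-1}h^{-1}\in\Gamma'$.

By induction, $hg_ih^{-1}\in\Gamma'$ for $0\le i\le q$. Thus
\[
hL_i=(hg_{i-1}h^{-1})^{-1}\,(hg_{i-1}L_i)\in\LL'\qquad(1\le i\le q).
\]
Finally, $\gamma_k=g_q\gamma$ gives $h\gamma h^{-1}\in\Gamma'$, which extends this to all $i\in\Z$.
\end{proof}

\subsection{From configurations of lines to commensurability}

Call $h\in G$ a \emph{commensuration} if $\Gamma\cap h^{-1}\Gamma'h$ has finite index in $\Gamma$. This subgroup is then cocompact, so it has finite index in $h^{-1}\Gamma'h$ as well. The property depends only on the coset $\Gamma'h$. We show that three well-chosen lines suffice to detect it.

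\begin{lem}\label{lem:triple}
There are three lines of $\LL$, one of which separates the other two, such that every $h\in G$ carrying all three into $\LL'$ is a commensuration.
\end{lem}

We call such a set of lines a \emph{test triple}.

\begin{proof}
We begin with two observations.

(a) \emph{The isometries that carry two given distinct lines of $\LL$ into $\LL'$ form finitely many cosets $\Gamma'h$.} Indeed, $\LL'$ is locally finite and $\Gamma'$ is cocompact. So there are finitely many $\Gamma'$-orbits of pairs of lines of $\LL'$ at a given positive distance, and the stabilizer in $G$ of each such pair is finite.

(b) \emph{If every line of $\LL$ is carried into $\LL'$ by one of $h_1,\dots,h_r$, then some $h_j$ is a commensuration.} To see this, fix $r+1$ lines of $\LL$, and let $\beta\in\Gamma$. Two of the images of these lines under $\beta$ are carried into $\LL'$ by the same $h_j$. By (a), the coset $\Gamma'h_j\beta$ then belongs to a finite set that does not depend on $\beta$. For fixed $j$, the elements $\beta$ giving any one such coset form a coset of $\Gamma\cap h_j^{-1}\Gamma'h_j$. So finitely many cosets of these subgroups cover $\Gamma$, and Fact \ref{fact:neumann} applies.

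Now choose $L^0\in\LL$, and lines $L^-,L^+\in\LL$ on opposite sides of it. Consider the isometries that carry $\{L^0,L^-\}$ or $\{L^0,L^+\}$ into $\LL'$ and are not commensurations. By (a), they form finitely many cosets $\Gamma'h_1,\dots,\Gamma'h_r$, possibly none. By (b), there is a line $L\in\LL\setminus\{L^0\}$ such that $h_jL\notin\LL'$ for all $j$. The required triple consists of $L$, $L^0$, and whichever of $L^\pm$ is separated from $L$ by $L^0$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We restate the theorem before proving it.

\begin{mainagain}
For each $g\ge2$ there exists $\epsilon_g>0$ such that every isospectral pair $(X,Y)$ of genus $g$, in which $X$ has a closed geodesic of length less than $\epsilon_g$, is a Sunada pair.
\end{mainagain}

\begin{proof}
Suppose that there are isospectral pairs $(X_n,Y_n)$ of genus $g$, none of them a Sunada pair, whose systoles tend to $0$.

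\emph{Step 1. Choosing a pair.} By Fact \ref{fact:bers} and Proposition \ref{prop:finite}, we may choose markings and pass to a subsequence so that all the pairs lie in $Z_\sigma\cap(\B\times\B')$, for one matching $\sigma$ and two Bers regions $\B,\B'$. We may also assume that the lengths of all pants curves converge. Define $m$ and $m'$ as in Lemma \ref{lem:families}.

By \eqref{eq:pinch} and Lemma \ref{lem:pants}(2), there is $c_0>0$ such that every primitive curve not in $m$ has length at least $c_0$ on every $X_n$, and likewise for $m'$ and $Y_n$. In particular, $m$ and $m'$ are nonempty. So Lemma \ref{lem:families} applies both to $\sigma$ and to $\sigma^{-1}$.

Put $D=168(g-1)$. Using Fact \ref{fact:comm}(1), fix $n$ so large that $X_n$ is not arithmetic and that all curves of $m$ and $m'$ have length less than $c_0/D$. Write $X=X_n=\Gamma\backslash\Ha$ and $Y=Y_n=\Gamma'\backslash\Ha$, and let $\LL$ and $\LL'$ be the sets of lines covering $m$ and $m'$. Choose $M$ satisfying both \eqref{eq:M} and the same condition with $X$ and $Y$ exchanged. We will show that $(X,Y)$ is a Sunada pair.

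\emph{Step 2. The surfaces are commensurable.} The endpoint pairs of the axes of $\Gamma$ are dense among pairs of boundary points. So the axis of some $\gamma\in\Gamma$ crosses a test triple. Replacing $\gamma$ by a power, we may assume that $q=i(\gamma,m)\ge3$.

By Lemma \ref{lem:families}, the curves $\sigma(\gamma_k)$ lie in finitely many $m'$-families. Apply Proposition \ref{prop:rigid} to each of these families, and choose $k\in M\Z^q$ outside all the resulting hyperplanes. Since $l_X(\gamma_k)=l_Y(\sigma(\gamma_k))$, we obtain $h\in G$ carrying the chain of $\gamma$ into $\LL'$. This chain contains the test triple, so $h$ is a commensuration.

Replace $\Gamma'$ by $h^{-1}\Gamma'h$, and $\LL'$ by $h^{-1}\LL'$. By Fact \ref{fact:comm}(2), the common commensurator $\Lambda$ of $\Gamma$ and $\Gamma'$ in $G$ is discrete, and contains each of them with index at most $D$.

We claim that $\LL=\LL'$ and that this set is $\Lambda$-invariant. Let $L\in\LL\cup\LL'$ and $\lambda\in\Lambda$. Then $\lambda L$ is the axis of a translation in $\Lambda$ of length less than $c_0/D$. Some power of this translation, with exponent at most $D$, lies in $\Gamma$, and it has length less than $c_0$. Hence $\lambda L\in\LL$. In the same way $\lambda L\in\LL'$, and the claim follows.

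We apply Lemma \ref{lem:triple} again to fix a test triple in this position. Every isometry that carries it into $\LL$ belongs to $\Lambda$.

\emph{Step 3. A well-matched element in each coset.} Let $N$ be the intersection of the $\Lambda$-conjugates of $\Gamma\cap\Gamma'$. It is normal and of finite index in $\Lambda$. Let $f\in\Lambda$ preserve orientation.

Choose $\nu\in N$ whose axis crosses the test triple. After changing $f$ within $fN$, we may assume that it does not send the attracting fixed point of $\nu$ to the repelling one. For large $j$, the element $\nu^jf\nu^j\in fN$ is then hyperbolic. As $j\to\infty$, its axis converges to the axis of $\nu$ and its translation length tends to infinity. So there is a hyperbolic $\gamma\in fN$ whose chain $(L_i)$ in $\LL$ contains the test triple and is shifted by $q\ge3$ places.

Let $s_i$ generate the stabilizer of $L_i$ in $N$, and put
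\[
\beta_k=s_1^{k_1}\cdots s_q^{k_q}\,\gamma\in fN\qquad(k\in\Z^q).
\]
Let $\lambda$ belong to a fixed finite set of representatives for $\Lambda/N$. Then $\lambda\beta_k\lambda^{-1}$ lies in $\Gamma$ if and only if $\lambda\gamma\lambda^{-1}$ does. In that case, in the notation of \eqref{eq:twist},
\[
\lambda\beta_k\lambda^{-1}=(\lambda\gamma\lambda^{-1})_{(e_1k_1,\dots,e_qk_q)}
\]
for some nonzero integers $e_i$ that do not depend on $k$.

Apply Lemma \ref{lem:families} and Proposition \ref{prop:rigid} to the family of $\lambda\gamma\lambda^{-1}$. For $k\in M\Z^q$ outside finitely many hyperplanes, the curve $\sigma(\lambda\beta_k\lambda^{-1})$ is represented by $(h\lambda)\beta_k(h\lambda)^{-1}$, where $h\lambda$ carries every $L_i$ into $\LL$. In particular $h\lambda$ carries the test triple into $\LL$, so $h\lambda\in\Lambda$. The same argument applies to $\Gamma'$ and $\sigma^{-1}$.

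Choose one $k$ that avoids the hyperplanes for all the representatives $\lambda$ and for both surfaces, and put $\beta=\beta_k$. Let $\mathcal A$ be the set of curves on $X$ represented by $\Lambda$-conjugates of $\beta$ lying in $\Gamma$, and define $\mathcal A'$ on $Y$ in the same way. Conjugation by $N$ changes no curve on either surface. So we have shown that $\sigma(\mathcal A)\subseteq\mathcal A'$ and $\sigma^{-1}(\mathcal A')\subseteq\mathcal A$, that is,
\begin{equation}\label{eq:AA}
\sigma(\mathcal A)=\mathcal A' .
\end{equation}

\emph{Step 4. The characters agree.} Let $\chi$ and $\chi'$ be the permutation characters of $\Lambda$ on $\Gamma\backslash\Lambda$ and on $\Gamma'\backslash\Lambda$. Both factor through $\Lambda/N$. Both vanish on orientation-reversing elements, which have no conjugates in $\Gamma$ or $\Gamma'$. So it suffices to show that $\chi(\beta)=\chi'(\beta)$ for the element $\beta\in fN$ of Step 3.

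Let $Q=\{\lambda\in\Lambda:\lambda\beta\lambda^{-1}=\beta^{\pm1}\}$. This discrete group preserves the axis of $\beta$, so it contains $\langle\beta\rangle$ with finite index. The number $\chi(\beta)$ counts the cosets $\Gamma\lambda$ with $\lambda\beta\lambda^{-1}\in\Gamma$. Sort these cosets by the curve $\alpha\in\mathcal A$ that $\lambda\beta\lambda^{-1}$ represents. The cosets that give one $\alpha$ form a single orbit under right multiplication by $Q$.

The stabilizer in $Q$ of such a coset is $Q\cap\lambda^{-1}\Gamma\lambda$. This is the maximal cyclic subgroup of $\lambda^{-1}\Gamma\lambda$ containing $\beta$, so the index of $\langle\beta\rangle$ in it is the exponent $e(\alpha)$ of $\alpha$. Therefore
\[
\chi(\beta)=[Q:\langle\beta\rangle]\sum_{\alpha\in\mathcal A}\frac1{e(\alpha)},
\qquad
\chi'(\beta)=[Q:\langle\beta\rangle]\sum_{\alpha\in\mathcal A'}\frac1{e(\alpha)} .
\]
A matching preserves exponents, so the two numbers are equal by \eqref{eq:AA}.

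Thus $\chi=\chi'$, and Definition \ref{def:sunada} holds with $W=N\backslash\Ha$, $F=\Lambda/N$, $H_1=\Gamma/N$ and $H_2=\Gamma'/N$. This contradicts the choice of $(X_n,Y_n)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Perlis \cite{Perlis} proved that two subgroups of index at most $6$ in a finite group are conjugate if they have the same permutation character. Conjugate subgroups give isometric quotients. So by Theorem \ref{thm:main}, a thin surface with a non-isometric partner covers the orbifold $O=W/F$ with degree $n\ge7$. This proves (1).

In genus $g$ there are finitely many topological types of such coverings, and each gives a family parametrized by the Teichm\"uller space of $O$. If $O$ is orientable, of genus $g_0$ with $r$ cone points, then its Euler characteristic satisfies $(2g-2)/n=|\chi(O)|\ge2g_0-2+r/2$. The dimension of the family is therefore
\[
6g_0-6+2r\ \le\ 4|\chi(O)|+2\ \le\ \frac{8g+6}7 .
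\]
If $O$ is not orientable, the dimension is half of that for its orientation double cover, hence at most $4|\chi(O)|+1$. This proves (2).

The Sunada pairs in $\T\times\T$ form a countable union of closed real-analytic submanifolds, each a copy of the Teichm\"uller space of an orbifold. By Theorem \ref{thm:main}, these cover the thin pairs in the given manifold, which form a nonempty open subset of it. By Baire's theorem, one of the submanifolds contains a nonempty open subset. By analytic continuation it contains the whole manifold. This proves (3).
\end{proof}

\section{Further questions}\label{sec:questions}

\begin{enumerate}
\item Are there only finitely many isospectral pairs of genus $g$ that are not Sunada pairs? By Theorem \ref{thm:main} and Proposition \ref{prop:finite}, they lie in bounded parts of finitely many sets $Z_\sigma$. Our method does not rule out a family of positive dimension along which no curve can be pinched.
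\item Can $\epsilon_g$ be computed, and can it be chosen independently of $g$? The proof of Proposition \ref{prop:finite} is not effective.
\item Buser and Courtois \cite{BC} proved that a finite number of eigenvalues decides whether two surfaces are isospectral. Their number depends on the genus and on a lower bound for the systole. Proposition \ref{prop:finite} is a finiteness statement for lengths that needs no such bound. Can the bound be removed for eigenvalues too?
\end{enumerate}

\appendix

\section{Proof of Lemma \ref{lem:pants}}\label{app}

Remove from a pair of pants the open half-collars of widths $w_a$, and call what remains its \emph{core}. A boundary component of the core has length $\ell_a\cosh w_a$, which tends to $1$ as $\ell_a\to0$. The core is the double of a truncated right-angled hexagon. This hexagon depends continuously on the three boundary lengths in the compact cube $[0,26(g-1)]^3$, where a length $0$ stands for a cusp cut off along a horocycle of length $1$. Hence, for $X\in\B$, the cores are uniformly bi-Lipschitz to a fixed compact pair of pants, by maps that respect the marking.

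In a half-collar the metric is $dt^2+\cosh^2t\,ds^2$. So pushing points along the perpendiculars to the boundary gives an $e^R$-Lipschitz retraction onto the core from its $R$-neighborhood in the pair of pants.

(1) The perpendicular in the class $b$ begins and ends by crossing half-collars, along segments of lengths $w_a$ and $w_{a'}$. Its remaining part has length $r_b$, so $r_b\ge0$. Extending a fixed arc of the core by two such segments shows that $r_b$ is bounded on $\B$. If $r_b(X)\le R$, then the remaining part retracts to an arc of length at most $Re^R$ in the core. Such arcs fall into finitely many classes, and this finite set does not depend on $X$.

(2) A fixed loop in the core gives the upper bound. A non-peripheral closed geodesic meets the core. If its length is $l\le R$, it retracts to an essential loop of length at most $e^Rl$ in the core. This gives both the finiteness and the lower bound.

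(3) The three seams of a pair of pants are the simple common perpendiculars between distinct boundary components. On either side of $L_i$, the feet of the lifted seams divide $L_i$ into intervals of length $\ell_i/2$. The common perpendicular from $L_i$ to $L_{i+1}$ starts at one of these feet only if it is itself a lifted seam, and this is a topological condition. So as $X$ varies in the connected set $\B$, its foot stays in the same closed interval. The same holds on the other side of $L_i$ for the perpendicular to $L_{i-1}$.

The two subdivisions of $L_i$ are displaced from each other by the twist parameter, up to a fixed multiple of $\ell_i/2$. Since the twist parameter lies in $[0,\ell_i]$, the ratio $x_i/\ell_i$ is bounded on $\B$. \qed

\end{document}
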